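# Which permittivities and permeabilities can be made from conductors?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs of permittivity and permeability tensors ε(x,ω), μ(x,ω) that arise by homogenization of the three-dimensional Maxwell equations from passive, reciprocal, non-magnetic constituents. No periodicity and no bound on the contrast are assumed. Besides passivity there is exactly one restriction, a matrix inequality whose isotropic form is μ(∞) ≥ 2/(1+ε(∞)). Every pair satisfying these conditions is a limit of perfect conductors in vacuum, at all frequencies of the upper half-plane simultaneously. In a weakly conducting host the convergence holds at all real frequencies, and arbitrary absorbing tensors can be prescribed at any finite set of them.

## 1. Introduction

Pendry, Holden, Robbins and Stewart [16] proposed that microstructured non-magnetic conductors can act as a magnetic medium. Kohn and Shipman [10] proved this for a two-dimensional model of ring resonators. We answer the general question behind that work: *which laws ε(x,ω), μ(x,ω) can be obtained in this way?*

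### Previous results

Rigorous derivations of artificial magnetism exist for particular three-dimensional designs: dielectric resonators [4], split rings [6], and perfectly conducting split rings [12]. Lamacz and Schweizer [11] obtained a negative index, using wires whose own permittivity is negative.

The strongest realizability results I know concern one fixed frequency. Bouchitté and Bourel [3] approximate any real symmetric ε. Milton [13] approximates any real symmetric pair (ε,μ) by laminating the materials of [3] and [6]. These results do not determine the possible dependence on frequency.

Complete characterizations are known for other problems. Camar-Eddine and Seppecher [7] found the closures of the static diffusion and elasticity functionals, and we borrow their strategy of successively enlarging a closed class. Milton and Seppecher [14] characterized the response functions of electromagnetic loop circuits, in a model with high-permeability wires and infinite speed of light.

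### Setting

Vacuum has ε = μ = I, and the time dependence is $e^{-i\omega t}$. Put $\lambda=-\omega^2$ and $\nu=\mu^{-1}$. Maxwell's equations become
$$\operatorname{curl}(\nu\operatorname{curl}E)+\lambda\varepsilon E=f\quad\text{in }\mathbb R^3. \tag{1}$$
The half-plane $\operatorname{Im}\omega>0$ corresponds to $\lambda\in\Lambda=\mathbb C\setminus(-\infty,0]$. We write $S[v]=Sv\cdot v$.

Fix a bounded open set Ω. A **law** is a pair of real symmetric matrices ε(x,λ), ν(x,λ), measurable in x and continuous in λ>0. They equal I outside Ω, and for each λ they are bounded and uniformly positive definite. Let $R(\lambda):f\mapsto E$ be the solution operator of (1) on $L^2$.

A **conductor** K is a finite union of disjoint compact convex polyhedra. Its solution operator $R_K(\lambda)$ is defined by the weak form of (1), with ε = ν = I, on $\{E\in H(\operatorname{curl}):E=0\text{ on }K\}$.

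Let $\mathcal B$ be the class of matrix-valued complete Bernstein functions,
$$Q(\lambda)=A+\lambda X+\int_{(0,\infty)}\frac{\lambda}{\lambda+t}\,d\rho(t). \tag{2}$$
Here A, X and the measure ρ are real symmetric and positive semidefinite, and $\int(1+t)^{-1}d\rho$ is finite.

For X ≥ 0 define the matrix Φ(X) by
$$\Phi(X)[b]=\min\Big\{\sum_{i=1}^3X[g_i]\ :\ g_i\in\mathbb R^3,\ \sum_{i=1}^3e_i\times g_i=b\Big\}. \tag{3}$$
In an orthonormal basis in which $X=\operatorname{diag}(\chi_1,\chi_2,\chi_3)$,
$$\Phi(X)=\operatorname{diag}\Big(\frac{\chi_2\chi_3}{\chi_2+\chi_3},\frac{\chi_1\chi_3}{\chi_1+\chi_3},\frac{\chi_1\chi_2}{\chi_1+\chi_2}\Big),$$
with 0/0 = 0. The map Φ is continuous, monotone, concave and homogeneous of degree one.

A law is **admissible** if, for almost every x,

- **(A1)** the functions λ(ε(x,λ)−I) and ν(x,λ)−I belong to $\mathcal B$;
- **(A2)** ν(x,λ)−I ≤ Φ(ε(x,λ)−I) for all λ>0.

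Under (A1), ε decreases and ν increases with λ. So (A2) is equivalent to the single inequality at λ = ∞.

### New results

**Theorem 1.** *For a law (ε,ν) the following are equivalent.*

*(a) It is admissible.*

*(b) There are conductors $K_n\subset\Omega$ such that $R_{K_n}(\lambda)\to R(\lambda)$ in the weak operator topology for every λ>0.*

*(c) The same convergence holds for a sequence of non-magnetic dielectrics $\varepsilon_n=(1+\kappa_n1_{K_n})I$, $\nu_n=I$, with constants $\kappa_n>0$.*

*(d) The same convergence holds for some sequence of laws that satisfy (A1) and have $\nu_n=I$.*

*In that case the convergence in (b) and (c) holds for every λ∈Λ.*

Statement (d) covers arbitrary arrangements of dielectrics, ohmic metals and Drude metals. As in [10], the fields that are averaged in the usual way are E and B.

For isotropic laws, (A2) reads
$$\mu(\infty)\ge\frac{2}{1+\varepsilon(\infty)}. \tag{4}$$
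This is stronger than the requirement ε(∞)μ(∞) ≥ 1 that signals do not outrun light. Consider, for example, the standard isotropic negative-index model
$$\varepsilon=\varepsilon_\infty-\frac{\omega_p^2}{\omega^2},\qquad \mu=1-\frac{F\omega^2}{\omega^2-\omega_0^2},\qquad 0<F<1 .$$
It is attainable if and only if $\varepsilon_\infty\ge(1+F)/(1-F)$.

For static isotropic two-phase composites, (4) is the infinite-contrast form of the phase-interchange inequality [2,15], which is also proved with null Lagrangians. Theorem 1 shows that its matrix form constrains all resonant microstructures, and that there are no further constraints.

At real frequencies we introduce a small loss.

**Theorem 2.** *Let (ε,ν) and $K_n$ be as in Theorem 1(b). Let D be an open ball containing $\overline\Omega$, let ω,σ>0, and put $z=-\omega^2-i\sigma\omega$. Fill $D\setminus K_n$ with a non-magnetic host of permittivity 1+iσ/ω, and illuminate it with a plane wave of frequency ω.*

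*Then the total electric fields converge weakly in $H_{\rm loc}(\operatorname{curl})$, and the far-field patterns converge uniformly. The limits are those of the body D with permittivity $(1+i\sigma/\omega)\varepsilon(x,z)$ and permeability $\nu(x,z)^{-1}$.*

**Corollary 3.** *Let $\omega_1,\dots,\omega_J>0$ be distinct. Let $\varepsilon_j,\mu_j$ be bounded measurable complex symmetric matrix fields on Ω with uniformly positive definite imaginary parts. For every sufficiently small σ>0 there is one sequence of conductors whose limit in Theorem 2 equals $(\varepsilon_j,\mu_j)$ in Ω at frequency $\omega_j$, for every j.*

For example, ε = μ = −1+iδ is attainable at any finite list of frequencies at once, for any δ>0.

The constructions use many separated length scales, and we give no rates. Homogenization can also produce limits that are not of the form (1), such as spatially nonlocal ones [5,18] and magnetoelectric ones. We do not classify those.

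## 2. Preliminaries

Put $\mathcal S=\{Q(\lambda)/\lambda:Q\in\mathcal B\}$, and allow matrices of any size. We use the following facts from [17, Chapters 2, 6, 7]. They extend from scalars to matrices by polarization.

- A positive semidefinite function on (0,∞) lies in $\mathcal B$ (respectively $\mathcal S$) exactly when it extends analytically to Λ with imaginary part ≥ 0 (respectively ≤ 0) in the upper half-plane.
- Both classes are closed under pointwise limits. By concavity or convexity, convergence at the rationals suffices.

It follows that inversion exchanges the positive definite members of $\mathcal B$ and $\mathcal S$. To check invertibility, suppose Q(z)v = 0 with z nonreal. The open mapping theorem forces $v^*Qv\equiv0$, so v = 0.

Until the end of Section 5, fields are real and λ ranges over the positive rationals, unless stated otherwise.

A **medium** m is a pair of measurable fields of quadratic forms ε(x,λ), ν(x,λ) ≥ I on $\mathbb R^3$. We allow ε to be +∞ outside a subspace. Thus a conductor is a medium, with ε = ∞ on K. A **material** is a medium independent of x, and it is **finite** if ε is finite. A **dielectric** is a medium with ν = I and with ε bounded and independent of λ.

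For a medium or a law, put
$$F(E;V)=\int_V\nu[\operatorname{curl}E]+\lambda\varepsilon[E],\qquad F(E)=F(E;\mathbb R^3),$$
with F = +∞ outside H(curl). This functional is convex and lower semicontinuous on $L^2$. Let Rf be the minimizer of $F-2\langle f,\cdot\rangle$. Then
$$\langle Rf,f\rangle=\max_E\,\big(2\langle f,E\rangle-F(E)\big),\qquad F(E)=\sup_f\,\big(2\langle f,E\rangle-\langle Rf,f\rangle\big). \tag{5}$$

We write $m_n\to m$ if $R_n(\lambda)\to R(\lambda)$ weakly for each λ. For media, 0 ≤ R(λ) ≤ 1/λ. Hence this convergence comes from a pseudometric, and diagonal arguments are allowed.

The convergence $m_n\to m$ is equivalent to Γ-convergence in the weak $L^2$ topology [8], that is, to the following two properties:

- $E_n\rightharpoonup E$ implies $\liminf F_n(E_n)\ge F(E)$.
- Every E has a *recovery sequence* $E_n\rightharpoonup E$ with $F_n(E_n)\to F(E)$.

Indeed, (5) gives the first property. The sequence $R_nf$ recovers Rf, and the range of R is dense in the domain of F for the energy norm. Conversely, the two properties imply convergence of the maxima in (5).

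In particular, $m_n\to m$ in two standard situations:

- **(M)** $m_n$ increases pointwise to m.
- **(B)** $m_n=m$ outside a fixed set, and on that set the coefficients are uniformly bounded for each λ and converge locally in measure.

In case (M), use monotone convergence and the lower semicontinuity of each $F_n$. In case (B), constant sequences recover, and the square roots of the coefficients converge strongly as multiplication operators, which gives the lower bound.

## 3. Necessity

**Proposition 4.** *If dielectrics $\varepsilon_n$ converge to a law (ε,ν), then the law is admissible.*

**Step 1: (A1).** Let $\Pi_j$ be finite-rank orthogonal projections increasing to the identity of $L^2$. By the spectral theorem, $\Pi_jR_n(\lambda)\Pi_j\in\mathcal S$. So its limit $\Pi_jR(\lambda)\Pi_j$ lies in $\mathcal S$. This limit is positive definite on the range of $\Pi_j$, because R is injective. By (5), for $E\in H(\operatorname{curl})$,
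$$F(E)=\lim_j\,(\Pi_jR(\lambda)\Pi_j)^{-1}[\Pi_jE].$$
Therefore F(E), as a function of λ, belongs to $\mathcal B$. A recovery sequence also shows that $F(E)\ge\|\operatorname{curl}E\|^2+\lambda\|E\|^2$.

For $\varphi\in C_c^\infty$, as k→∞,
$$F\big(\nabla(k^{-1}\varphi\sin(k\xi\cdot x))\big)\to\tfrac12\int\varphi^2\lambda\varepsilon[\xi],\qquad
F\big(k^{-1}\varphi\sin(k\xi\cdot x)\,a\big)\to\tfrac12\int\varphi^2\nu[\xi\times a]. \tag{6}$$
Concentrate $\varphi^2$ at a common Lebesgue point of the coefficients for all rational λ. We find that λε and ν lie in $\mathcal B$ and that ε,ν ≥ I. In the representation (2), λε therefore has X ≥ I and ν has A ≥ I. This proves (A1).

**Step 2: ν is bounded as λ→∞.** Let $u\in C_c^\infty$, and let $E_n$ recover ∇u. Then $\limsup\|E_n\|^2\le\int\varepsilon[\nabla u]$. Put $\varphi_k=k^{-1}\sin kx_i$. We have
$$F_n(\varphi_kE_n)\le\big(\|E_n\|+k^{-1}\|\operatorname{curl}E_n\|\big)^2+k^{-2}F_n(E_n).$$
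Let n→∞ and then k→∞. The lower bound gives
$$\tfrac12\int\nu[e_i\times\nabla u]\le\int\varepsilon[\nabla u].$$
Take u radial, concentrate it at a Lebesgue point, and sum over i. This gives tr ν ≤ 3 tr ε. Since ε decreases in λ, the monotone limits ε(x,∞) and ν(x,∞) are bounded.

**Step 3: blow-up.** Let $x_0$ be a Lebesgue point of ε(·,λ) and ν(·,λ) for λ = 1,2,…,∞. For each integer k, scaling shows that
$$(\varepsilon,\nu)(x_0+x/k,\ k^2\lambda)$$
is the limit of the dielectrics $\varepsilon_n(x_0+x/k)$.

For fixed λ and j, and large k, these coefficients lie between their values at the parameters j and ∞. Let k→∞ and then j→∞. The coefficients converge boundedly and locally in measure to the constants
$$\varepsilon_0=I+X:=\varepsilon(x_0,\infty),\qquad \nu_0:=\nu(x_0,\infty).$$
By (B) and a diagonal argument, some dielectrics, again denoted $\varepsilon_n$, converge to the λ-independent material $(\varepsilon_0,\nu_0)$. It remains to prove $\nu_0-I\le\Phi(X)$.

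**Step 4: the two energies separate.** Call a sequence $W_n\rightharpoonup W$ *tame* if $\|\operatorname{curl}W_n\|^2+\int\varepsilon_n[W_n]$ is bounded. Let λ→0 and λ→∞ in the lower bound. For tame sequences we obtain
$$\liminf\|\operatorname{curl}W_n\|^2\ge\int\nu_0[\operatorname{curl}W],\qquad \liminf\int\varepsilon_n[W_n]\ge\int\varepsilon_0[W]. \tag{7}$$
For $u\in C_c^\infty$, let $P_n^u$ recover ∇u at λ = 1. By (7),
$$\operatorname{curl}P_n^u\to0\ \text{ in }L^2,\qquad \int\varepsilon_n[P_n^u]\to\int\varepsilon_0[\nabla u].$$
Apply the second inequality in (7) to $P_n^u+tW_n$, and let t→0 from both sides. This gives $\int\varepsilon_nP_n^u\cdot W_n\to\int\varepsilon_0\nabla u\cdot W$ for every tame sequence. In particular,
$$\int\varphi\,\varepsilon_nP_n^u\cdot P_n^v\to\int\varphi\,\varepsilon_0\nabla u\cdot\nabla v\qquad(\varphi,u,v\in C_c^\infty). \tag{8}$$

**Step 5: test fields.** Consider a finite sum $E=\sum_\alpha\varphi_\alpha\nabla u_\alpha$ with $\varphi_\alpha,u_\alpha\in C_c^\infty$. Put $g_i=\sum_\alpha\partial_i\varphi_\alpha\nabla u_\alpha$. We claim that
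$$\int(\nu_0-I)[\operatorname{curl}E]\le\sum_i\int X[g_i]. \tag{9}$$

Let $k_\alpha=\nabla\varphi_\alpha$ and $w_\alpha=P_n^{u_\alpha}-\nabla u_\alpha$, so that $w_\alpha\rightharpoonup0$. The tame sequence $W_n=\sum\varphi_\alpha P_n^{u_\alpha}$ converges weakly to E, and
$$\operatorname{curl}W_n=\operatorname{curl}E+\sum k_\alpha\times w_\alpha+o(1)\quad\text{in }L^2 .$$
By (7), the left side of (9) is at most $\liminf\|\sum k_\alpha\times w_\alpha\|^2$. Now use the algebraic identity
$$\Big|\sum_\alpha k_\alpha\times w_\alpha\Big|^2=\sum_i\Big|\sum_\alpha\partial_i\varphi_\alpha\,w_\alpha\Big|^2-\Big(\sum_\alpha k_\alpha\cdot w_\alpha\Big)^2+\sum_{\alpha,\beta}(k_\alpha\times k_\beta)\cdot(w_\alpha\times w_\beta).$$
The integral of the last term tends to zero by the div–curl lemma. The middle term is nonpositive. For the first term, put $g_{i,n}=\sum_\alpha\partial_i\varphi_\alpha P_n^{u_\alpha}$, which converges weakly to $g_i$. By $\varepsilon_n\ge I$ and (8),
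$$\limsup\|g_{i,n}-g_i\|^2\le\lim\int\varepsilon_n[g_{i,n}]-\|g_i\|^2=\int X[g_i].$$
This proves (9).

**Step 6: the best representation.** Let $E\in C_c^\infty(\mathbb R^3;\mathbb R^3)$. Choose minimizers $g_i(x)$ in (3) for $b=\operatorname{curl}E(x)$, depending linearly on b. The matrix $S_{ij}=\partial_iE_j-g_i\cdot e_j$ is symmetric, because $\sum e_i\times(\partial_iE-g_i)=0$. Hence
$$E=\sum_j\Big(E_j-\sum_iS_{ij}x_i\Big)\nabla x_j+\sum_{i,j}S_{ij}\nabla\big(\tfrac12x_ix_j\big).$$
Cut off the polynomials outside the support of E. This is then a representation as in Step 5, and it satisfies
$$\sum_\alpha\partial_i\varphi_\alpha\nabla u_\alpha=\partial_iE-\sum_jS_{ij}e_j=g_i .$$
Thus (9) gives $\int(\nu_0-I-\Phi(X))[\operatorname{curl}E]\le0$ for every such E. The second family of test fields in (6) yields $\nu_0-I\le\Phi(X)$. ∎

## 4. Rules for building media

Call a medium m **available** if the following holds for every bounded open set U and every background medium $m_0$. The medium equal to m in U and to $m_0$ elsewhere is a limit of media that equal $m_0$ outside U and consist, in U, of vacuum and a conductor K⊂U.

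Vacuum is available. Availability is preserved by rotations.

**Lemma 5.**

*(i) Suppose m agrees with an available medium on each set of a locally finite family of disjoint open sets covering almost all of $\mathbb R^3$. Then m is available.*

*(ii) Increasing limits of available media are available. So are almost everywhere limits of available media that are uniformly bounded for each λ.*

*(iii) Let $m_\eta$ be available media. Let m be a material whose ε is finite exactly on a subspace L. Suppose that for each λ and each bounded open V, as η→0:*

- ***(LB)** If $E_\eta\rightharpoonup E$ in H(curl), then $\liminf F_\eta(E_\eta;V)\ge F(E;V)$.*
- ***(UB)** For each $E\in C_c^\infty(\mathbb R^3;L)$ there are fields $E_\eta\rightharpoonup E$ with $F_\eta(E_\eta;V)\to F(E;V)$. They are supported in a fixed compact set, and $E_\eta$ and $\operatorname{curl}E_\eta$ are bounded in $L^\infty$.*

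*Then m is available.*

*Proof.* For (i), replace the finitely many pieces in U one at a time, treating the others as background. Part (ii) follows from (M) and (B).

For (iii), exhaust U up to a null set by an increasing sequence of sets V⋐U, each a finite union of open cubes with disjoint closures. We compare three media, all equal to $m_0$ outside U:

- $m^U$ equals m in U;
- $m^V$ equals m in V and vacuum in U∖V;
- $m_\eta^V$ equals $m_\eta$ in V and vacuum in U∖V.

We claim that for every f,
$$\langle R^Uf,f\rangle\le\liminf_\eta\langle R_\eta^Vf,f\rangle\le\limsup_\eta\langle R_\eta^Vf,f\rangle\le\langle R^Vf,f\rangle. \tag{10}$$
Since $m^V\to m^U$ by (M), the claim and a diagonal argument prove (iii).

The last inequality in (10) follows from (5), from (LB), and from lower semicontinuity outside V.

For the first inequality, take E with $F^U(E)<\infty$. Choose $\psi\in C_c^\infty(U)$ equal to 1 near $\overline V$, and a mollifier $\rho_\delta$. The fields $\psi(\rho_\delta*E)+(1-\psi)E$ converge to E in the energy norm of $F^U$. So we may assume that E is smooth near $\overline V$.

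Apply (UB) to a field $\tilde E\in C_c^\infty(\mathbb R^3;L)$ that equals E on V. Take the Helmholtz decomposition
$$d_\eta:=\tilde E_\eta-\tilde E=\nabla u_\eta+z_\eta,\qquad \operatorname{div}z_\eta=0,\quad u_\eta\in L^6 .$$
Both $u_\eta$ and $z_\eta$ tend weakly to zero in $H^1_{\rm loc}$, hence strongly in $L^2_{\rm loc}$. Take $\varphi\in C_c^\infty(U;[0,1])$ equal to 1 on V, and set
$$E_\eta=E+\nabla(\varphi u_\eta)+\varphi z_\eta .$$
This field equals $\tilde E_\eta$ in V and E outside U. In $L^2$,
$$E_\eta=E+\varphi d_\eta+o(1),\qquad\operatorname{curl}E_\eta=\operatorname{curl}E+\varphi\operatorname{curl}d_\eta+o(1).$$
In U∖V the medium $m_\eta^V$ is vacuum, whose energy density is at most that of m. Therefore
$$\limsup F_\eta^V(E_\eta)\le F^U(E)+C\,|\operatorname{supp}\varphi\setminus V|^{1/2},$$
with C independent of φ. The last term can be made arbitrarily small. Now (5) gives the first inequality in (10). ∎

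We need one fact about layered structures. Let n be a unit vector, let h be bounded and 1-periodic with mean $\bar h$, and let $E_\eta\rightharpoonup E$ in H(curl). Write $y=x\cdot n/\eta$. Then
$$h(y)\,n\times E_\eta\rightharpoonup\bar h\,n\times E,\qquad h(y)\,n\cdot\operatorname{curl}E_\eta\rightharpoonup\bar h\,n\cdot\operatorname{curl}E. \tag{11}$$
To see this, take a periodic primitive H of $h-\bar h$. Expand $\operatorname{curl}(\eta H(y)E_\eta)$ and $\operatorname{div}(\eta H(y)\operatorname{curl}E_\eta)$, both of which tend to zero as distributions.

The next lemma is the classical lamination formula, in the form we need.

**Lemma 6.** *Let $(\varepsilon_1,\nu_1)$ and $(\varepsilon_2,\nu_2)$ be available materials, and let 0<θ<1. Assume that $\varepsilon_2$ is finite, and that $\varepsilon_1$ is finite either everywhere or exactly on $n^\perp$. Then the following material is available:*
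$$\begin{aligned}\varepsilon[E]&=\min_{a\in\mathbb R}\ \theta\varepsilon_1[E+(1-\theta)an]+(1-\theta)\varepsilon_2[E-\theta an],\\ \nu[B]&=\min_{b\perp n}\ \theta\nu_1[B+(1-\theta)b]+(1-\theta)\nu_2[B-\theta b].\end{aligned} \tag{12}$$

*Proof.* Let χ be the 1-periodic indicator of (0,θ). Let $m_\eta$ be the first material where χ(y) = 1 and the second elsewhere. It is available by Lemma 5(i).

For (LB), take a subsequence of bounded energy along which $\chi E_\eta\rightharpoonup\theta E^1$ and $(1-\chi)E_\eta\rightharpoonup(1-\theta)E^2$. Define $B^1,B^2$ in the same way from $\operatorname{curl}E_\eta$. By (11), $E^1-E^2$ is parallel to n and $B^1-B^2$ is orthogonal to n. Expanding $\int_V\chi\,\varepsilon_1[E_\eta-E^1]\ge0$ gives
$$\liminf\int_V\chi\,\varepsilon_1[E_\eta]\ge\theta\int_V\varepsilon_1[E^1].$$
The other three terms are treated in the same way.

For (UB), let a(x) and b(x) be the minimizers in (12) for E(x) and curl E(x). Let s be periodic with $s'=\chi-\theta$. Choose h(x)⊥n with $n\times h=b-\nabla a\times n$. Then
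$$E_\eta=E+s'(y)\,a\,n+\eta s(y)h,\qquad\operatorname{curl}E_\eta=\operatorname{curl}E+s'(y)\,b+O(\eta).$$
Since h⊥n, the constraint $E_\eta\cdot n=0$ in the first material holds exactly when it is imposed. The energies converge as required. ∎

Two consequences of (12) will be used.

**Thin layers.** Let both materials be finite. Suppose $\varepsilon_1=I+\theta^{-1}r(\lambda)\,\xi\otimes\xi$ with n⊥ξ. The rank-one part contributes $r(\xi\cdot E)^2$, whatever a is. The remainder lies between the harmonic and arithmetic means of I and $\varepsilon_2$. Hence, as θ→0,
$$\varepsilon\to\varepsilon_2+r\,\xi\otimes\xi. \tag{13}$$
Likewise, if $\nu_1=I+\theta^{-1}r\,\xi\otimes\xi$ and n is parallel to ξ, then $\nu\to\nu_2+r\,\xi\otimes\xi$. If $\nu_1=I$, then $\nu\to\nu_2$ for every n.

**Lamination with vacuum.** Let the first material be $(I+X_1,I+M_1)$ with $X_1,M_1>0$, and let the second be vacuum. The laminate is $(I+X_*,I+M_*)$, where
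$$\theta X_*^{-1}=X_1^{-1}+(1-\theta)\,n\otimes n,\qquad\theta M_*^{-1}=M_1^{-1}+(1-\theta)(I-n\otimes n). \tag{14}$$
This is Tartar's formula [19]. It follows by Legendre transformation from
$$X_*[E]=\theta\min_a\Big(X_1[E+an]+\frac{a^2}{1-\theta}\Big)$$
and the analogous expression for $M_*$.

## 5. Sufficiency

### 5.1 Dielectrics from conductors

Let $\theta=\sqrt\eta$. Let $m_\eta$ consist of vacuum and the perfectly conducting rods on which $(x_1/\eta,x_2/\eta)\in[0,\theta]^2$ modulo $\mathbb Z^2$. This medium is available: intersect the rods with the closed cubes used in the proof of Lemma 5, and apply (M).

We apply Lemma 5(iii) to show that the material ε = diag(1,1,∞), ν = I is available.

For (LB), it suffices to show that bounded energy in V forces $E_3=0$ in V. Solve $-\Delta v=\theta^{-2}1_{[0,\theta]^2}-1$ on the two-dimensional unit torus, and put $A=(\partial_2v,-\partial_1v,0)$. Then $\|A\|_{L^2}\le C/\theta$ and $\operatorname{curl}A=-(\Delta v)e_3$. Since $E_\eta$ vanishes on the rods in V, for $\varphi\in C_c^\infty(V)$ we get
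$$-\int\varphi E_{\eta,3}=\int\eta A(x/\eta)\cdot\operatorname{curl}(\varphi E_\eta)=O(\eta/\theta)\to0.$$

For (UB), let p be the periodic indicator of (θ,1), and take
$$E_\eta=\big(p(x_1/\eta)E_1,\ p(x_2/\eta)E_2,\ 0\big).$$
This field vanishes on the rods. Its curl contains no derivative of p, so $E_\eta\to E$ strongly in H(curl), with uniform bounds.

Now laminate this material with vacuum, with normal $e_3$. We obtain $(I+s\,e_3\otimes e_3,\,I)$ for every s>0. By rotations and (13), every constant dielectric is available. Averaging over small cubes and using Lemma 5(i),(ii), we conclude that **all dielectrics, and all their increasing limits, are available.**

### 5.2 A resonant layer

One construction supplies both the electric and the magnetic resonances.

Fix 0<θ<1. Let c and g be functions on [0,θ] that are symmetric about θ/2. Assume that g is Lipschitz, and that c is bounded above and below by positive constants. Define
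$$q(e,b)=\min_{w\in H^1(0,\theta)}\ \int_0^\theta\big(w'^2+\lambda c\,(w-ge)^2\big)\,dy+\frac{(b+w(\theta)-w(0))^2}{1-\theta}. \tag{15}$$
Splitting w into its even and odd parts about θ/2 gives
$$q(e,b)=\alpha(\lambda)e^2+\beta(\lambda)b^2 .$$
Here α ≥ 0, and β ≥ 1 by the Cauchy–Schwarz inequality.

**Lemma 7.** *For every 0<τ<1 the following material is available:*
$$\varepsilon=\operatorname{diag}\Big(1+\frac{\tau\alpha}{\lambda},\ \frac1{1-\tau},\ 1+\frac{\tau\theta}{1-\theta}\Big),\qquad\nu^{-1}=\operatorname{diag}\Big(1-\tau+\frac\tau\beta,\ 1,\ 1\Big). \tag{16}$$

*Proof.* The material (16) is the laminate, with normal $e_2$ and fraction τ, of vacuum and
$$\varepsilon=\operatorname{diag}\Big(1+\frac\alpha\lambda,\ \infty,\ \frac1{1-\theta}\Big),\qquad\nu=\operatorname{diag}(\beta,1,1). \tag{17}$$
By Lemma 6, it suffices to show that (17) is available.

Let $y=x_3/\eta$ modulo 1. Let $m_\eta$ be vacuum for θ<y<1. In the layers 0<y<θ, let ν = I and
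$$\varepsilon_\eta[E]=\begin{cases}|E|^2+c(y)\big(E_2/\eta-g(y)E_1\big)^2&\text{if }E_3=0,\\+\infty&\text{otherwise.}\end{cases}$$
This medium is available by Section 5.1. We check the hypotheses of Lemma 5(iii), writing B = curl E.

*(LB).* Take a subsequence with bounded energy in V. Then $w_\eta=1_{\{y<\theta\}}E_{\eta,2}/\eta$ is bounded in $L^2(V)$. Pass to two-scale limits in the variable y, as in [1].

By (11), the limits of $E_{\eta,1}$ and $E_{\eta,2}$ do not depend on y. The second vanishes for y<θ, so $E_2=0$ in V. The limit of $E_{\eta,3}$ vanishes for y<θ and has mean $E_3$. Its mean square is therefore at least $E_3^2/(1-\theta)$.

Let w(x,y) and b(x,y) be the limits of $w_\eta$ and $(\operatorname{curl}E_\eta)_1$. In the layers, $(\operatorname{curl}E_\eta)_1=-\partial_3E_{\eta,2}$. Test this identity with φ(x)ψ(y), where $\varphi\in C_c^\infty(V)$ and $\psi\in C_c^\infty(0,\theta)$. We obtain $b=-\partial_yw$ on (0,θ). Since b has mean $B_1$,
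$$\int_\theta^1b^2\,dy\ge\frac{(B_1+w(x,\theta)-w(x,0))^2}{1-\theta}.$$
By two-scale lower semicontinuity, the lower limit of the energies is at least
$$\int_V q(E_1,B_1)+B_2^2+B_3^2+\lambda E_1^2+\frac{\lambda E_3^2}{1-\theta}.$$
This is the energy of (17).

*(UB).* Let $E=(E_1,0,E_3)$ be smooth with compact support. Let w(x,·) be the minimizer in (15) for $(E_1(x),B_1(x))$. It depends linearly on these two numbers and is Lipschitz in y. Extend it affinely over [θ,1] to a continuous periodic function of y.

Let $p=1_{(\theta,1)}/(1-\theta)$, and let P be a periodic primitive of p−1. Set
$$E_\eta=\big(E_1+\eta P(y)\,\partial_1E_3,\ \ \eta w(x,y),\ \ p(y)E_3\big).$$
Since $B_1=\partial_2E_3$,
$$\operatorname{curl}E_\eta=(pB_1-\partial_yw,\ B_2,\ B_3)+O(\eta).$$
The first entry equals $-\partial_yw$ in the layers. Elsewhere it equals $(B_1+w(x,\theta)-w(x,0))/(1-\theta)$. Hence the energies converge to that of (17). ∎

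### 5.3 Arbitrary electric dispersion

Fix a>0 and θ = 1/2. Choose g with $\int g'^2=a/\tau$, and let c be a constant tending to infinity. Testing (15) with w = g gives α ≤ a/τ. The minimizers tend to g in $L^2$, so lower semicontinuity gives α→a/τ.

Now let τ→0 in (16). We obtain the Drude material
$$\big(I+a\lambda^{-1}e_1\otimes e_1,\ I\big).$$
Laminate it with vacuum, with normal $e_1$ and fraction θ′. Its first entry becomes
$$1+\frac{\theta'a}{\lambda+(1-\theta')a}.$$
Thus $\big(I+\frac{s}{\lambda+t}\,\xi\otimes\xi,\ I\big)$ is available for all s,t>0 and all ξ.

By (2), every $Q\in\mathcal B$ is a pointwise limit of finite sums of terms
$$\frac{s\lambda}{\lambda+t}\,\xi\otimes\xi,\qquad s,t>0. \tag{18}$$
Repeated use of (13) therefore proves:

**(E)** *If (ε,ν) is a finite available material and $Q\in\mathcal B$, then (ε+Q/λ, ν) is available.*

### 5.4 Arbitrary magnetic dispersion

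Let $\mathcal N$ be the pointwise closure of the set of functions ν(λ) for which (ε,ν) is available with some finite, λ-independent ε. By Lemma 6, $\mathcal N$ is closed under the second formula in (12).

Take g = 0 in Lemma 7. Then α = 0, so the permittivity in (16) does not depend on λ. Let the measures c(y)dy converge weakly to $2\gamma(\delta_0+\delta_\theta)$, with γ>0. The embedding $H^1(0,\theta)\subset C[0,\theta]$ is compact, so the minima in (15) converge. Writing d = w(0)−w(θ), we find
$$\beta\to\min_d\Big(\frac{d^2}\theta+\lambda\gamma d^2+\frac{(1-d)^2}{1-\theta}\Big)=1+\frac{\theta}{1-\theta}\,\frac{\lambda}{\lambda+t},\qquad t=\frac1{\theta(1-\theta)\gamma}.$$
The reciprocal of this limit is the lossless resonator permeability of [10,16].

Let τ→1 and rotate. It follows that I plus any term (18) belongs to $\mathcal N$. The magnetic version of (13) now gives:

**(H)** *$I+C\in\mathcal N$ for every $C\in\mathcal B$.*

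### 5.5 Attaining the bound

Statement (H) gives no control on the accompanying permittivity. Three laminations with vacuum reduce it to the optimal value.

Let (ε,ν) be a material satisfying (A1) and (A2). Write
$$\varepsilon=I+X+Q/\lambda,\qquad\nu=I+M,$$
where $X=\varepsilon(\infty)-I$. Then $Q,M\in\mathcal B$ and M(λ) ≤ Φ(X). By (E), it suffices to show that (I+X, I+M) is available.

Concavity and homogeneity give Φ(X+4δI) ≥ Φ(X)+2δI. We may replace (X,M) by (X+4δI, M+δI) and let δ→0 at the end. So assume that
$$X=\operatorname{diag}(\chi_1,\chi_2,\chi_3)>0,\qquad 0<M(\lambda)<\Phi(X).$$
Choose $\theta_3,\theta_2,\theta_1\in(0,1)$, in this order, so that
$$\frac{1-\theta_3}{\theta_3}=\frac1{\chi_3},\qquad\frac{1-\theta_2}{\theta_2\theta_3}=\frac1{\chi_2},\qquad\frac{1-\theta_1}{\theta_1\theta_2\theta_3}=\frac1{\chi_1}.$$
Put $\vartheta=\theta_1\theta_2\theta_3$.

The function $M^{-1}-\Phi(X)^{-1}$ is positive definite, and it lies in $\mathcal S$ by the analytic characterization. Hence
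$$C:=\vartheta^{-1}\big(M^{-1}-\Phi(X)^{-1}\big)^{-1}\in\mathcal B.$$
By (H), there are available materials $(I+Y_k,\,I+C_k)$ with constant $Y_k$ and with $C_k\to C$ pointwise. By (E), we may assume $Y_k>0$.

Laminate with vacuum three times, using the normals $e_1,e_2,e_3$ and the fractions $\theta_1,\theta_2,\theta_3$. Call the result $(I+X_k,\,I+M_k)$. For each λ and all large k, (14) gives
$$X_k^{-1}=(\vartheta Y_k)^{-1}+\sum_i\chi_i^{-1}e_i\otimes e_i=(\vartheta Y_k)^{-1}+X^{-1},$$
$$M_k^{-1}=(\vartheta C_k)^{-1}+\sum_i\chi_i^{-1}(I-e_i\otimes e_i)=(\vartheta C_k)^{-1}+\Phi(X)^{-1}.$$
Thus $X_k\le X$ and $M_k\to M$. Apply (E) with $Q=\lambda(X-X_k)$ to see that $(I+X,\,I+M_k)$ is available. Its limit (I+X, I+M) is then available too.

### 5.6 Proof of Theorem 1

Assume (a). The materials satisfying (A1) and (A2) form a closed convex set, since Φ is continuous and concave. So the average of the law over any cube is such a material, and it is available by Section 5.5. The averages over dyadic cubes converge boundedly and almost everywhere, for each rational λ. By Lemma 5, the law is available.

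Take U = Ω and vacuum as background. This gives the convergence in (b) at rational λ. By (M) and a diagonal argument, the same holds for (c).

We now pass to all λ∈Λ. Let $s=\sqrt\lambda$ with Re s>0. By (2), Re(Q(λ)/s) ≥ 0 for $Q\in\mathcal B$. Hence the sesquilinear form of (1), divided by s, is coercive, and R(λ) is analytic on Λ. For conductors and dielectrics, the spectral theorem gives
$$\|R_n(\lambda)\|\le\operatorname{dist}\big(\lambda,(-\infty,0]\big)^{-1}. \tag{19}$$
Vitali's theorem extends the convergence to Λ. Thus (a) implies (b) and (c), and the last assertion of the theorem holds.

Clearly (c) implies (d). Conductors are limits of dielectrics by (M). The laws in (d) are admissible, so they are limits of dielectrics by what we have just proved. Therefore (b) and (d) each imply (a), by Proposition 4. ∎

## 6. Real frequencies

### Proof of Theorem 2

Put k = z in D and k = −ω² outside D. The total field $E_n$ vanishes on $K_n$ and solves $\operatorname{curl}\operatorname{curl}E_n+kE_n=0$ off $K_n$. Its scattered part satisfies the Silver–Müller radiation condition.

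*Uniqueness.* Consider a solution of the effective problem with zero incident field. By (A1), in D we have
$$\operatorname{Im}\nu(x,z)\le0,\qquad\operatorname{Im}\big(z\varepsilon(x,z)\big)\le-\sigma\omega I.$$
Test with $\bar E$ on a large ball and take imaginary parts. Both $\int_D|E|^2$ and the outgoing flux must vanish. By Rellich's lemma, E = 0.

The same argument gives uniqueness for $K_n$. Existence of $E_n$ then follows from the standard Fredholm theory of scattering by Lipschitz conductors [9].

*Compactness.* As in [10], we normalize first. Fix a ball D′⋑D, and put
$$t_n=\max\big(1,\|E_n\|_{L^2(D')}\big),\qquad W_n=E_n/t_n .$$
Interior regularity near a sphere between ∂D and ∂D′, together with the Stratton–Chu formula, bounds $W_n$ in $L^2_{\rm loc}(\mathbb R^3)$. Testing with $\varphi^2\overline{W_n}$ then bounds it in $H_{\rm loc}(\operatorname{curl})$.

Pass to a subsequence along which $W_n\rightharpoonup W$ and $1/t_n$ converges. Away from $\overline\Omega\cup\partial D$ the fields solve a Helmholtz equation with constant coefficients, so they converge smoothly there. In particular, the radiation condition and the far-field pattern pass to the limit.

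Off $\overline\Omega$ we have $\operatorname{div}(kW_n)=0$. The div–curl lemma gives $k|W_n-W|^2\to0$ there in the sense of distributions. Since Re k = −ω², it follows that $W_n\to W$ in $L^2_{\rm loc}(\mathbb R^3\setminus\overline\Omega)$.

*Identification.* Take $\psi\in C_c^\infty(D)$ equal to 1 near $\overline\Omega$. Then
$$\psi W_n=R_{K_n}(z)h_n,\qquad h_n=\operatorname{curl}(\nabla\psi\times W_n)+\nabla\psi\times\operatorname{curl}W_n .$$
The fields $h_n$ converge in $L^2$ to the corresponding expression h for W. Theorem 1 gives ψW = R(z)h. So W solves the effective scattering problem with incident amplitude $\lim 1/t_n$.

Suppose $t_n\to\infty$ along a subsequence. Then W = 0 by uniqueness, so $h_n\to0$. By (19), $\psi W_n\to0$ in $L^2$. Also $(1-\psi)W_n\to0$ in $L^2(D')$. This contradicts $\|W_n\|_{L^2(D')}=1$.

Hence $t_n$ is bounded, and uniqueness gives convergence of the whole sequence $E_n$. ∎

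### Proof of Corollary 3

Put $z_j=-\omega_j^2-i\sigma\omega_j$. For small σ, the scalar functions
$$p_j^\pm(\lambda)=\frac{\sqrt\sigma}{\omega_j^2}\,\frac{\lambda}{\lambda+\omega_j^2\mp\sqrt\sigma},\qquad p_j^0(\lambda)=\frac{\sigma}{\omega_j}\,\frac{\lambda}{\lambda+\omega_j^2}$$
belong to $\mathcal B$ and are $O(\sqrt\sigma)$ uniformly on (0,∞). As σ→0,
$$p_j^\pm(z_l)\to\pm\delta_{jl},\qquad p_j^0(z_l)\to-i\,\delta_{jl}.$$

Let $T_j(x)$ be complex symmetric matrices with $|T_j|\le N-1$ and $\operatorname{Im}T_j\le-cI$, where N and c>0 do not depend on x or σ. We seek
$$Q=\sum_j\big(A_jp_j^++N p_j^-I+B_jp_j^0\big)\quad\text{with}\quad Q(z_l)=T_l\ \text{ for all }l.$$
This is a real linear system for real symmetric matrices $A_j,B_j$. As σ→0 it tends to the system $A_j-NI-iB_j=T_j$. So for small σ it has a bounded measurable solution with $A_j,B_j\ge0$. Then $Q(x,\cdot)\in\mathcal B$, and $Q=O(\sqrt\sigma)$ on (0,∞).

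Apply this construction to $T_j=\mu_j^{-1}-I$ and call the result M. Its hypothesis holds because
$$\operatorname{Im}\mu_j^{-1}=-\mu_j^{-1}(\operatorname{Im}\mu_j)(\mu_j^{-1})^*.$$
Apply it also to $T_j=-\omega_j^2\varepsilon_j-2z_jI$ and call the result Q.

In Ω set ε = 2I+Q/λ and ν = I+M. For small σ,
$$M\le\tfrac12I=\Phi(I)\le\Phi(\varepsilon-I),$$
so this law is admissible. It satisfies $(1+i\sigma/\omega_j)\,\varepsilon(x,z_j)=\varepsilon_j(x)$ and $\nu(x,z_j)^{-1}=\mu_j(x)$. Theorems 1 and 2 complete the proof. ∎
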